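\documentclass[english]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newcommand{\proc}[1]{\medbreak\noindent\textit{#1}}
\newcommand{\e}{\mathrm e}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\U}{\mathcal U}
\newcommand{\OO}{\mathcal O}
\newcommand{\V}{\mathcal V}
\newcommand{\F}{\mathcal F}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\phi}{\varphi}

\begin{document}
\title[Rigidity of Lyapunov spectra]{Renewal laws and rigidity of Lyapunov spectra for analytic Farey systems and expanding circle maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the problem of recovering a nonlinear map from its Lyapunov spectrum. We first show that, among the real-analytic Farey systems close to the Farey map, the Lyapunov spectrum is a complete invariant of analytic conjugacy. The same holds for the spectrum of the jump transformation, which is then close to the Gauss map. We next consider real-analytic expanding circle maps of arbitrary degree. On a $C^2$-open and dense set of these, two maps have the same Lyapunov spectrum if and only if they are finite analytic covers of one and the same map. A map in this set is also determined up to covers, among all analytic expanding maps, by the unmarked multipliers of its periodic orbits. The proofs rest on a second order renewal law for the pressure at low temperature, from which the map can be read off in a linearising coordinate.
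\end{abstract}
\maketitle

\section{Introduction and statement of results}

This paper deals with two classes of one-dimensional maps. The first consists of the \emph{Farey systems}. By this we mean the maps $F$ of $\U:=[0,1]$ which have two real-analytic inverse branches $\phi_0,\phi_1:\U\to\U$ satisfying
\[
\phi_0(0)=0,\qquad \phi_0(1)=\phi_1(1),\qquad \phi_1(0)=1,\qquad \phi_1'<0<\phi_0',
\]
and $|\phi_i'(x)|<1$ for $x>0$. The fixed point at the origin is allowed to be indifferent. The \emph{jump transformation} $L_F$ of such a system is the map with inverse branches $\phi_0^{n-1}\circ\phi_1$, $n\in\N$. For $\phi_0(x)=x/(1+x)$ and $\phi_1(x)=1/(1+x)$, the maps $F$ and $L_F$ are the Farey map and the Gauss map. We topologise the Farey systems by the $C^2$-distance of their inverse branches. The second class consists of the \emph{expanding circle maps}, that is, the maps $f$ of $\T:=\R/\Z$ with $f'>1$. These are real-analytic unless stated otherwise.

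If $S$ is any of these maps, its \emph{Lyapunov spectrum} is the function
\[
\sigma_S(s):=\dim_H\Bigl\{x:\lim_{n\to\infty}\frac1n\log|(S^n)'(x)|=s\Bigr\},\qquad s\in\R .
\]
For the Farey map and the Gauss map it was determined by Kesseb\"ohmer and Stratmann \cite{KS}. Kesseb\"ohmer, Munday and Stratmann \cite{KMS} computed it for the piecewise linear $\alpha$-Farey and $\alpha$-L\"uroth maps, and showed how strongly its shape depends on the partition $\alpha$. Our aim is to go in the opposite direction, from the function $\sigma_S$ back to the map $S$. This is the problem of \emph{multifractal rigidity}, which was raised by Barreira, Pesin and Schmeling \cite{BPS}. Since a smooth change of coordinates does not affect $\sigma_S$, the most one can hope to recover is the conjugacy class of $S$.

\begin{thm}[Rigidity for Farey systems]\label{farey}
The Farey map has a neighbourhood $\mathcal N$ such that the following are equivalent for any two Farey systems $F,\tilde F\in\mathcal N$.
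\begin{enumerate}
\item $F$ and $\tilde F$ have the same Lyapunov spectrum.
\item $L_F$ and $L_{\tilde F}$ have the same Lyapunov spectrum.
\item $F$ and $\tilde F$ are conjugate by a real-analytic diffeomorphism of $\U$.
\end{enumerate}
\end{thm}

On the circle we obtain a global result. Here there is a further source of equal spectra. We say that $f$ and $g$ have a \emph{common quotient} if there are a real-analytic map $k:\T\to\T$ and real-analytic local diffeomorphisms $\pi_1,\pi_2:\T\to\T$ such that
\[
\pi_1\circ f=k\circ\pi_1\qquad\text{and}\qquad \pi_2\circ g=k\circ\pi_2 .
\]
We call $f$ \emph{locked} if it has a periodic orbit $\OO$, with Lyapunov exponent $\chi$, such that for some $c>0$ we have
\begin{equation}\label{locked}
\log (f^n)'(x)\geq n\chi+c\sum_{j=0}^{n-1}\dist(f^j(x),\OO)\qquad\text{whenever } f^n(x)=x .
\end{equation}
For instance, this is the case if the set on which $f'$ attains its minimum is a periodic orbit.

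\begin{thm}[Rigidity for expanding circle maps]\label{circle}\hspace{1cm}
\begin{enumerate}
\item With respect to the $C^2$-topology, the locked maps form an open and dense subset of the real-analytic expanding circle maps.
\item Two locked real-analytic expanding circle maps have the same Lyapunov spectrum if and only if they have a common quotient.
\end{enumerate}
\end{thm}

The maps in (2) need not be close to each other or to a linear map, and no arithmetic condition is imposed on their multipliers. Our last theorem concerns the \emph{unmarked multiplier spectrum} of $f$. This is the sequence of multisets $\{(f^n)'(x):f^n(x)=x\}$, $n\in\N$, with no record of which point carries which multiplier.

\begin{thm}[Rigidity of the unmarked multiplier spectrum]\label{unmarked}
Let $f$ and $g$ be real-analytic expanding circle maps with the same unmarked multiplier spectrum. If one of them is locked, then they have a common quotient.
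\end{thm}

\proc{Remark 1.} The examples in Section \ref{examples} show that Theorem \ref{farey} fails on the class of all Farey systems, and that in Theorem \ref{circle} a common quotient cannot be replaced by a conjugacy. We do not know whether in Theorem \ref{circle} (2) it is enough for one of the two maps to be locked. We also do not know whether the locked maps are dense in the analytic topology. The density statement in Theorem \ref{circle} (1) is derived from a theorem of Huang, Xu and Yang \cite{HXY}.
\medbreak

Section \ref{prelim} recalls the passage from the Lyapunov spectrum to the pressure function, and contains the facts about locked maps which we need.

Section \ref{renewal} is the core of the paper. At low temperature, an orbit stays near one periodic orbit and makes rare excursions. The pressure then solves a renewal equation, of the same type as the one defining the $\alpha$-Farey free energy in \cite{KMS}. We expand its solution to second order. The first order only gives the cost of the cheapest excursions. The second order gives the interaction between two such excursions, for every large separation.

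In Section \ref{rigidity} we identify these interactions with the values of an analytic function along a geometric sequence. This function determines the map, and the theorems follow. Section \ref{examples} contains the examples.

\proc{Remark 2.} The positive results on multifractal rigidity which we know of concern systems given by finitely many parameters. Barreira, Pesin and Schmeling \cite{BPS} treated piecewise linear maps with two branches. Pollicott and Weiss \cite{PW} showed that the pressure function determines a generic locally constant potential, and also that it does not determine every H\"older potential. Further counterexamples are due to Barreira and Saraiva \cite{BS}. In contrast, the conjugacy classes in Theorems \ref{farey} and \ref{circle} form infinite-dimensional families.

It is a classical theorem of Shub and Sullivan \cite{SS} that the \emph{marked} multipliers determine an expanding circle map. For unmarked multipliers, Drach and Kaloshin \cite{DK} proved a local rigidity theorem for smooth maps, under a sparsity assumption on the spectrum. Theorem \ref{unmarked} requires analyticity, but it is global and needs no sparsity.

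Several ideas used below come from earlier work. Analytic data have been read off from orbits which follow a homoclinic orbit by De Simoi, Kaloshin and Leguil \cite{DKL}, for the marked length spectrum of billiards, and by Ji and Xie \cite{JX}, for rational maps. The first order decay of the pressure at low temperature is a familiar topic in ergodic optimisation, see \cite{BLL}. Our second order term is the analogue of the second virial coefficient of a lattice gas. The arguments in Section \ref{sec:locked} are in the spirit of \cite{YH} and \cite{CLT}.
\medbreak

\section{Preliminary discussion of spectra and locked maps}\label{prelim}

Throughout, $C$ and $c$ denote positive constants and $q$ denotes a constant in $(0,1)$. Their values may change from one occurrence to the next.

\subsection{Lyapunov spectra and pressure}
For $S$ as in the introduction, the \emph{pressure function}
\[
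P_S(u):=\lim_{n\to\infty}\frac1n\log\sum_{y\in S^{-n}(x)}|(S^n)'(y)|^{-u}
\]
is convex and does not depend on $x$. It is finite on $\R$ for circle maps and Farey systems, and it is finite for large $u$ for jump transformations. For circle maps the sum may also be taken over the fixed points of $S^n$. We use the following known result. It is due to Weiss \cite{W} for expanding maps, to Gelfert and Rams \cite{GR} in the parabolic case, and to Jaerisch and Kesseb\"ohmer \cite{JK} for countably many branches. See also \cite{KS}.

\medbreak\noindent\textbf{The multifractal formalism.} \emph{Suppose that $P_S$ is not affine. Let $s_-$ and $s_+$ be the infimum and the supremum of the slopes of $-P_S$, where $s_+=\infty$ for a jump transformation. Then $\sigma_S$ vanishes outside $[s_-,s_+]$, and}
\[
\sigma_S(s)=\inf_{u\in\R}\bigl(u+s^{-1}P_S(u)\bigr)>0\qquad\text{\emph{for }} s\in(s_-,s_+).
\]

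This applies to all maps in Theorems \ref{farey} and \ref{circle} (2), since they have periodic orbits with different exponents. The interval $(s_-,s_+)$ is the interior of $\{\sigma_S>0\}$. By Legendre duality,
\begin{equation}\label{legendre}
P_S(u)=\sup_{s_-<s<s_+}s\,(\sigma_S(s)-u)
\end{equation}
on the interior of $\{P_S<\infty\}$. Hence equal spectra give equal pressure functions there.

\subsection{Locked maps}\label{sec:locked}
In this subsection, expanding circle maps need only be $C^2$. Let $\OO$ be a periodic orbit of $f$ with exponent $\chi$. For a point $x=f^n(x)$ we write $x_j:=f^j(x)$, and we call $\log(f^n)'(x)-n\chi$ its \emph{excess}. Let $n_\delta$ be the number of $0\le j<n$ with $\dist(x_j,\OO)\ge\delta$. If $\delta$ is small, the distance to $\OO$ grows geometrically for as long as it is below $\delta$. Therefore,
\begin{equation}\label{escape}
\sum_{j:\ \dist(x_j,\OO)<\delta}\dist(x_j,\OO)\le C_0\,\delta\, n_\delta .
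\end{equation}
Here $C_0$ does not depend on $\delta$, and it can be kept under $C^1$-small perturbations of $f$. So $f$ is locked at $\OO$ if and only if, for some small $\delta$, the excess is always at least a fixed positive multiple of $n_\delta$.

Recall that every orbit segment $x_0,\dots,x_n$ is followed by an orbit of period $n$, within distance $Cq^{n-j}\dist(x_0,x_n)$ at time $j$. For a locked map this gives
\begin{equation}\label{segments}
\log(f^n)'(x)\ge n\chi+c\sum_{j=0}^{n-1}\dist(f^j(x),\OO)-C\qquad\text{for all }x\in\T,\ n\in\N .
\end{equation}

\begin{lem}\label{open}
The locked maps form a $C^2$-open set.
\end{lem}
\begin{proof}
Let $f$ be locked at $\OO$, and let $g$ be at $C^2$-distance $\eta$ from $f$. For small $\eta$ there is a homeomorphism $h$, within $C\eta$ of the identity, such that $g\circ h=h\circ f$. The function $Y:=\log g'\circ h-\log f'$ satisfies $|Y|\le C\eta$. Let $\bar Y$ be its mean on $\OO$.

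Fix a small $\delta$, and let $(x_j)$ be an orbit of $f$ of period $n$, different from $\OO$. On each maximal stretch of times for which $\dist(x_j,\OO)<\delta$, it follows an orbit $(z_j)$ in $\OO$. At $i$ steps before the end of the stretch, both $\dist(x_j,z_j)$ and $\dist(h(x_j),h(z_j))$ are at most $Cq^i$. Thus $|Y(x_j)-Y(z_j)|\le C\min\{\eta,q^i\}$. There are at most $n_\delta$ stretches, and so
\[
\Bigl|\sum_{j=0}^{n-1}Y(x_j)-n\bar Y\Bigr|\le C\sqrt\eta\; n_\delta .
\]
Hence the excess of the $g$-orbit $(h(x_j))$ over $h(\OO)$ is at least $(c-C\sqrt\eta)\,n_\delta$. For small $\eta$, at most $n_\delta$ of its points are at distance $2\delta$ or more from $h(\OO)$. This shows that $g$ is locked at $h(\OO)$.
\end{proof}

\begin{lem}\label{dense}
If $\OO$ has the least exponent among the periodic orbits of $f$, then $f$ is a $C^2$-limit of locked maps.
\end{lem}
\begin{proof}
For small $\delta$, choose a smooth function $b$ supported in the open $\delta$-neighbourhood of $\OO$, such that $|b(x)|\le\dist(x,\OO)$ and $b'\le1$, with $b'=1$ on $\OO$. Put $f_\epsilon(x):=f(x-\epsilon b(x))$. Then $f_\epsilon\to f$ in $C^2$ as $\epsilon\searrow0$, and $\OO$ is a periodic orbit of $f_\epsilon$ with exponent $\chi+\log(1-\epsilon)$.

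Let $(x_j)$ be an orbit of $f_\epsilon$ of period $n$. The points $z_j:=x_j-\epsilon b(x_j)$ form a periodic pseudo-orbit of $f$, whose errors add up to $\epsilon\sum|b(x_j)|\le C_0\epsilon\delta n_\delta$ by \eqref{escape}. It is shadowed by a periodic orbit $(y_j)$ of $f$ with $\sum\dist(z_j,y_j)\le C\epsilon\delta n_\delta$, where $C$ depends only on $f$ and $\OO$. The excess of $(y_j)$ is non-negative, and therefore
\begin{align*}
\sum_{j=0}^{n-1}\log f_\epsilon'(x_j)&=\sum_{j=0}^{n-1}\log f'(z_j)+\sum_{j=0}^{n-1}\log(1-\epsilon b'(x_j))\\
&\ge n\chi-C\epsilon\delta n_\delta+n\log(1-\epsilon)+\epsilon n_\delta .
\end{align*}
If $\delta$ is chosen with $C\delta\le1/2$, it follows that $f_\epsilon$ is locked for all small $\epsilon>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{circle} (1)]
The main theorem of \cite{HXY} states that there is an open and dense set of $C^2$ expanding circle maps for which the invariant probability measure of least Lyapunov exponent is unique and is supported on a periodic orbit. By Lemmas \ref{open} and \ref{dense}, the locked maps are therefore open and dense among the $C^2$ expanding maps. The assertion follows because the real-analytic maps are $C^2$-dense.
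\end{proof}

The next lemma is only needed for Theorem \ref{unmarked}.

\begin{lem}\label{gap}
Suppose that every periodic orbit other than $\OO$, taken with its least period, has excess at least $c_1>0$. Then $f$ is locked at $\OO$.
\end{lem}
\begin{proof}
The number $\chi$ is the least exponent of a periodic orbit, and hence of an invariant measure. By the sub-action theorem of \cite{CLT}, there is a H\"older function $u$ such that $V:=\log f'-\chi+u-u\circ f\ge0$. The excess of a periodic orbit is the sum of $V$ along it.

Fix a small $\delta$. It suffices to find $N\in\N$ and $c>0$ such that $\sum_{|j|\le N}V(y_j)\ge c$ for every two-sided orbit $(y_j)$ with $\dist(y_0,\OO)\ge\delta$. If these do not exist, compactness yields such an orbit on which $V$ vanishes identically. A segment of this orbit whose endpoints are sufficiently close is followed closely by a periodic orbit of excess less than $c_1$, and this must be $\OO$. There are such segments in the distant future and in the distant past. Hence $(y_j)$ comes arbitrarily close to any given point of $\OO$, both at positive and at negative times. So there is also such a segment which contains $y_0$. This contradicts $\dist(y_0,\OO)\ge\delta$.
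\end{proof}

\subsection{Two coordinates for a locked map}\label{sec:coord}
Let $f$ be real-analytic, of degree $d$, and locked at an orbit $\OO$ of period $p$. Fix a lift $x_0\in\R$ of a point of $\OO$. Let $\F$ be the lift of $f^p$ which fixes $x_0$, and put $\lambda:=\F'(x_0)=\e^{p\chi}$. The \emph{Koenigs map} $K:=\lim_{n\to\infty}\lambda^n(\F^{-n}-x_0)$ is a real-analytic diffeomorphism of $\R$ with $K\circ\F=\lambda K$. The function
\[
\log K'(x)=\sum_{n=1}^\infty\log\frac{\lambda}{\F'(\F^{-n}(x))}
\]
is Lipschitz on $\R$.

The second coordinate comes from the topological conjugacy between $f$ and multiplication by $d$. It is an increasing homeomorphism $\theta$ of $\R$, with $\theta(x_0)=0$ and $\theta(x+1)=\theta(x)+1$, in which every lift of $f$ takes the form $\xi\mapsto d\xi+\beta$. Since $x_0$ is periodic, $\beta$ is rational. In this coordinate, $\F$ is multiplication by $d^p$. For $s\in\R$ we put $T_s(x):=\theta^{-1}(\theta(x)+s)$.

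\begin{lem}\label{displacement}
Let $K_1$ be a non-zero multiple of $K$, let $s\ne0$, and put $R(y):=K_1\circ T_s\circ K_1^{-1}(y)-y$. Then $R$ is bounded, it has no limit at $+\infty$ and no limit at $-\infty$, and
\begin{equation}\label{mean}
\lim_{Y\to\infty}\frac1Y\int_{-Y}^Y|R(y)|\,dy=0 .
\end{equation}
\end{lem}
\begin{proof}
We may assume that $K_1=K$. The map $T_s$ has no fixed point and commutes with $x\mapsto x+1$, so $|T_s(x)-x|$ lies between two positive constants. Since $\log K'$ is Lipschitz, $|R(K(x))|$ is comparable to $K'(x)$, uniformly in $x$.

Let $I_0:=[x_0-1,x_0+1]$. The intervals $\F^n(I_0)$ exhaust $\R$, and
\begin{equation}\label{Kprime}
K'(\F^n(x))=K'(x)\,\lambda^n/(\F^n)'(x).
\end{equation}
By \eqref{segments}, the functions $\lambda^n/(\F^n)'$ are uniformly bounded. Hence $K'$ and $R$ are bounded. Moreover, these functions tend to zero almost everywhere, by \eqref{segments} and the ergodic theorem for the absolutely continuous invariant measure of $f$. By dominated convergence,
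\[
\int_{\lambda^nK(I_0)}|R(y)|\,dy\le C\int_{\F^n(I_0)}K'(x)^2\,dx=C\lambda^n\int_{I_0}K'(x)^2\frac{\lambda^n}{(\F^n)'(x)}\,dx=o(\lambda^n).
\]
This proves \eqref{mean}. In particular, a limit of $R$ at $\pm\infty$ could only be zero. However, \eqref{Kprime} shows that $K'$ is constant along each of the two sequences $\F^n(x_0\pm1)$, and these tend to $\pm\infty$.
\end{proof}

\section{Renewal theory}\label{renewal}

We work in a setting which covers all three applications. An \emph{excursion system} consists of the following data. There is a finite or countable alphabet with at least two letters, one of which is denoted by $o$. Each letter $b$ has a \emph{length} $|b|\in\N$ and a \emph{size} $\|b\|\in\N_0$, where $\|b\|=0$ if and only if $b=o$. Length and size are extended additively to finite words, and we put $p:=|o|$. Finally, each finite word $v$ has an \emph{energy} $E(v)$. We require that for all words $v,v'$ and all $k,n\in\N$:
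\begin{itemize}
\item[(E1)] $E(\emptyset)=0$ and $E(ov)=E(vo)=E(v)$;
\item[(E2)] $E(v)\ge c\|v\|$, and at most $C^k$ letters have size $k$;
\item[(E3)] $|E(vo^nv')-E(v)-E(v')|\le C\|v\|q^n$.
\end{itemize}
The \emph{free energy} of the system is
\[
Q(t):=\inf\Bigl\{r\in\R:\sum_v\e^{-tE(v)-r|v|}<\infty\Bigr\},
\]
where the sum is over all finite words. A non-empty word is called \emph{reduced} if it neither begins nor ends with $o$. Let $\Delta>0$ be the infimum of the energies of the reduced words, and let $\V$ be the set of reduced words of energy $\Delta$.

\begin{lem}\label{low}
The set $\V$ is finite and non-empty. Moreover, there exists $\epsilon\in(0,\Delta/4)$ with the following properties. No reduced word has its energy in $(\Delta,\Delta+2\epsilon]$, and all but finitely many reduced words of energy at most $2\Delta+\epsilon$ are of the form $vo^nv'$ with $v,v'\in\V$.
\end{lem}
\begin{proof}
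By (E2), the reduced words $w$ with $E(w)\le3\Delta$ have bounded size. So, for each $N$, only finitely many of them do not contain $o^N$. Each of the others can be written as $vo^nv'$, with $v,v'$ reduced and $n\ge N$. By (E3) we then have
\[
E(w)\ge E(v)+E(v')-Cq^N .
\]
Taking $N$ large, we see that only finitely many reduced words have energy at most $3\Delta/2$. This gives the assertion on $\V$ and an $\epsilon$ with the first property. If now $E(w)\le2\Delta+\epsilon$ and $Cq^N\le\epsilon$, then $E(v)$ and $E(v')$ are at most $\Delta+2\epsilon$, and hence $v,v'\in\V$.
\end{proof}

For $v,v'\in\V$ we define the \emph{interactions}
\[
J_{v,v'}(n):=E(vo^nv')-2\Delta .
\]
By (E3), they are $O(q^n)$. We fix $n_0$ so large that the words $vo^nv'$, with $v,v'\in\V$ and $n\ge n_0$, are pairwise distinct and satisfy $|J_{v,v'}(n)|\le\epsilon$.

\begin{prop}[Second order renewal law]\label{second}
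As $t\to\infty$, we have $pQ(t)\sim\#\V\cdot\e^{-\Delta t}$. More precisely, there is a finite linear combination $X(t)$ of real exponentials such that
\[
pQ(t)=X(t)+\e^{-2\Delta t}\sum_{v,v'\in\V}\ \sum_{n\ge n_0}\bigl(\e^{-tJ_{v,v'}(n)}-1\bigr)+O\bigl(\e^{-(2\Delta+\epsilon/2)t}\bigr).
\]
\end{prop}
\begin{proof}
Let $t$ be large, and let $L$ be the least integer with $q^L\le\e^{-3\Delta t}$, so that $L=O(t)$. We write $O^*$ for a bound which holds up to a fixed power of $t$. Let $\mathcal C$ be the set of reduced words which do not contain $o^L$.

We first derive a renewal equation. The letter $o$ and the words $o^Lv$, $v\in\mathcal C$, freely generate a monoid. This monoid contains $o^Lw$ for every word $w$. By (E1), we may therefore restrict the sum in the definition of $Q(t)$ to it. Suppose that the generators other than $o$ in a word $w$ of the monoid are $o^Lv_1,\dots,o^Lv_k$. By removing them one at a time from the left and using (E1)--(E3), we obtain
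\[
(1-\eta)\sum_{i=1}^kE(v_i)\le E(w)\le(1+\eta)\sum_{i=1}^kE(v_i),\qquad\text{where }\eta=O(\e^{-3\Delta t}).
\]
If $E(w)$ is replaced by either of these bounds, the sum over the monoid becomes a geometric series. Consequently, $Q(t)$ lies between the two positive solutions $r$ of the renewal equations
\begin{equation}\label{reneq}
1-\e^{-pr}=\sum_{v\in\mathcal C}\e^{-t'E(v)-r(pL+|v|)},\qquad t'=(1\pm\eta)t .
\end{equation}

To see that these solutions exist, note that $\mathcal C$ contains at most $(CL)^k$ words of size $k$. Fix $A>0$. By treating the sizes $k\le A/c$ and $k>A/c$ separately, and using (E2) for the latter, we find
\begin{equation}\label{tail}
\sum_{v\in\mathcal C,\ E(v)\ge A}\e^{-t'E(v)}=O^*(\e^{-At}).
\end{equation}
In particular, the right-hand side of \eqref{reneq} is finite for $r=0$. By monotonicity, \eqref{reneq} has a unique positive solution $r$, and $r=O^*(\e^{-\Delta t})$. It suffices to prove the proposition with this $r$ in place of $Q(t)$, for an $X$ which does not depend on the sign in \eqref{reneq}.

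Put $m:=\#\V$. Using Lemma \ref{low} and \eqref{tail} in \eqref{reneq}, we first get
\begin{equation}\label{first}
pr=m\,\e^{-\Delta t}+O^*\bigl(\e^{-(\Delta+2\epsilon)t}\bigr).
\end{equation}
We now expand \eqref{reneq} up to errors $O^*(\e^{-(2\Delta+\epsilon)t})$. By \eqref{tail}, the words of energy greater than $2\Delta+\epsilon$ can be dropped. The remaining words have bounded size, and so they have length $O(L)$ and are $O^*(1)$ in number. For these we may replace $t'$ by $t$. For those not in $\V$, we may also replace $\e^{-r(pL+|v|)}$ by $1$, since their energy exceeds $\Delta+2\epsilon$. For $v\in\V$ we replace this factor by $1-r(pL+|v|)$. On the left-hand side we use $1-\e^{-pr}=pr-(pr)^2/2+O(r^3)$. Inserting \eqref{first} in the quadratic terms, we arrive at
\[
pr=\sum_{\substack{v\in\mathcal C\\ E(v)\le2\Delta+\epsilon}}\e^{-tE(v)}-\Bigl(m^2L+\frac mp\sum_{v\in\V}|v|-\frac{m^2}2\Bigr)\e^{-2\Delta t}+O^*\bigl(\e^{-(2\Delta+\epsilon)t}\bigr).
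\]
By Lemma \ref{low}, the first sum consists of a fixed finite set of terms, together with the $m^2(L-n_0)$ terms given by the words $vo^nv'$ with $v,v'\in\V$ and $n_0\le n<L$. Subtracting $\e^{-2\Delta t}$ from each of the latter absorbs the term involving $L$. Finally, the sum over $n$ can be extended to infinity, because $\sum_{n\ge L}|\e^{-tJ_{v,v'}(n)}-1|=O(tq^L)$.
\end{proof}

The interactions accumulate at zero, so they cannot be recovered one after the other by comparing growth rates. We use a standard uniqueness argument for Laplace transforms instead.

\begin{lem}\label{laplace}
Let $(s_k)$ be a finite or infinite sequence of distinct non-zero real numbers, which tends to zero if it is infinite, and let $\sum_k|c_ks_k|<\infty$. Suppose that, for some $\epsilon>0$,
\[
\Phi(t):=c_0+\sum_{k\ge1}c_k(\e^{-ts_k}-1)=O(\e^{-\epsilon t})\qquad\text{as }t\to+\infty .
\]
Then $c_k=0$ for all $k\geq1$ with $s_k<\epsilon$.
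\end{lem}
\begin{proof}
After moving finitely many terms into the error and changing $c_0$, we may assume that $\sup_ks_k<\epsilon$. The function $\e^{\epsilon t}\Phi(t)$ is entire and of exponential type. It is $O(1+|t|)$ on the half-plane $\operatorname{Re}t\le0$, and it is bounded on the positive real axis. By the Phragm\'en--Lindel\"of principle, applied in the two remaining quadrants, it is $O(1+|t|)$ everywhere. So it is a polynomial. It tends to zero as $t\to-\infty$, and hence it vanishes identically. Therefore the absolutely convergent series $-\Phi'(i\tau)=\sum_kc_ks_k\e^{-i\tau s_k}$ vanishes for all $\tau\in\R$. This forces $c_k=0$ for all $k\geq1$.
\end{proof}

\begin{cor}\label{match}
If two excursion systems have the same free energy for all large $t$, then $\Delta=\tilde\Delta$, and for all $s\ne0$ sufficiently close to zero we have
\[
\frac1p\,\#\{(v,v',n):J_{v,v'}(n)=s\}=\frac1{\tilde p}\,\#\{(\tilde v,\tilde v',n):\tilde J_{\tilde v,\tilde v'}(n)=s\}.
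\]
\end{cor}
\begin{proof}
The first order law gives $\Delta=\tilde\Delta$. Now subtract the two expansions of $Q(t)$ given by Proposition \ref{second}, multiply by $\e^{2\Delta t}$, and apply Lemma \ref{laplace}. The functions $X$ and $\tilde X$, and the indices $n$ below $n_0$ or $\tilde n_0$, affect only finitely many values of $s$.
\end{proof}

\section{Multifractal rigidity for Farey systems and circle maps}\label{rigidity}

\subsection{Farey systems}
Let $F$ be a Farey system and let $x^*$ be the fixed point of $\phi_1$. Put $\rho:=\phi_1'(x^*)\in(-1,0)$ and $\chi:=-\log|\rho|$. The Koenigs map $K:=\lim_{n\to\infty}\rho^{-n}(\phi_1^n-x^*)$ is real-analytic on $\U$. It satisfies $K\circ\phi_1=\rho K$ and
\[
\log K'(x)=\sum_{n=0}^\infty\log\bigl(\phi_1'(\phi_1^n(x))/\rho\bigr).
\]
We define
\[
W(x):=-\log\frac{K'(\phi_0(x))\,\phi_0'(x)}{K'(x)},\qquad V:=\chi-W,\qquad \omega:=W'(x^*)\,K(\phi_0(x^*)).
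\]
The series shows that $x^*$, $\rho$, $\omega$ and $W\in C^1(\U)$ depend continuously on $F$. Let $\gamma:=(1+\sqrt5)/2$. For the Farey map we have $x^*=1/\gamma$ and $\rho=-\gamma^{-2}$, and $K'(x)$ is a constant multiple of $(x+\gamma)^{-2}$. This gives
\begin{equation}\label{VFarey}
V(x)=2\log\frac{x+\gamma}{\gamma x+1}.
\end{equation}
This function has negative derivative on $\U$ and vanishes at $x=1$. We can therefore choose $c_0>0$ and the neighbourhood $\mathcal N$ such that every $F\in\mathcal N$ has the following properties.
\begin{itemize}
\item[(a)] $W'>0$ and $\phi_0''<0$ on $\U$.
\item[(b)] $V\ge2c_0$ on $[0,9/10]$, and $V\ge-c_0$ on $\U$.
\item[(c)] $1/3<\phi_0(1)<x^*<9/10$ and $\phi_1(\phi_0(1/3))<9/10$.
\item[(d)] $|\rho|<1/2$, and any two values of $\omega\neq0$ on $\mathcal N$ have their ratio in $(1/2,2)$.
\end{itemize}

For a binary word $v=v_1\cdots v_n$, put $\phi_v:=\phi_{v_1}\circ\dots\circ\phi_{v_n}$. Define the points $x_n:=x^*$ and $x_{j-1}:=\phi_{v_j}(x_j)$. We say that the letter $v_j$ is \emph{applied at} $x_j$. By the chain rule,
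\begin{equation}\label{chain}
-\log|(K\circ\phi_v)'(x^*)|=\chi\cdot\#\{j:v_j=1\}+\sum_{j:\ v_j=0}W(x_j).
\end{equation}

To $F$ we attach the alphabet $\{0,1\}$, with $o:=1$, both lengths equal to $1$, and $\|0\|:=1$. To $L_F$ we attach the alphabet of the blocks $0^{n-1}1$, $n\in\N$. Here $o:=1$, every block has length $1$, and $\|0^{n-1}1\|:=\lceil\log n\rceil$. The energies are, respectively,
\[
E(v):=\sum_{j:\ v_j=0}V(x_j)\qquad\text{and}\qquad E^*(v):=\sum_{j:\ v_j=0}W(x_j).
\]

\begin{lem}\label{fareysystems}
For $F\in\mathcal N$ these are excursion systems, with free energies
\[
Q(t)=P_F(-t)-t\chi\qquad\text{and}\qquad Q^*(t)=P_{L_F}(t)+t\chi .
\]
In the first we have $\V=\{0\}$ and $\Delta=V(x^*)$. In the second we have $\V=\{01\}$ and $\Delta=W(x^*)$.
\end{lem}
\begin{proof}
The formulae for the free energies follow from \eqref{chain}, since $\log K'$ is bounded. Condition (E1) is clear.

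Consider (E2) for $E$. The rightmost zero of a word is applied at $x^*$. Suppose that a zero $v_j$ is applied at a point $x_j>9/10$. Then (c) implies that $v_{j+1}=1$, that $v_{j+2}=0$, and that $x_{j+2}<1/3$. We pair $v_j$ with $v_{j+2}$. These pairs are disjoint and do not involve the rightmost zero. By (b), each pair contributes at least $c_0$ to $E(v)$, and each unpaired zero contributes at least $2c_0$. Hence a word with $k\ge1$ zeros satisfies
\[
E(v)\ge V(x^*)+c_0(k-1)/2 .
\]
This gives (E2) and $\V=\{0\}$.

Next consider (E2) for $E^*$. We have $W(0)=-\log\phi_0'(0)\ge1-\phi_0'(0)\ge0$. So (a) gives, for $x>0$,
\[
W(x)\ge c\,(1-\phi_0'(0)+x)\ge c'\log\frac{x}{\phi_0(x)}>0\qquad\text{and}\qquad\frac1{\phi_0(x)}\ge\frac1x+c .
\]
The zeros of a block $0^{n-1}1$ are applied at $x,\phi_0(x),\dots,\phi_0^{n-2}(x)$, for some $x\in\phi_1(\U)\subset[1/3,1]$. Together they contribute at least
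\[
c'\log\frac x{\phi_0^{n-1}(x)}\ge c'\log\bigl(1+c(n-1)/3\bigr)\ge c''\lceil\log n\rceil .
\]
This gives (E2). Since the rightmost zero contributes $W(x^*)$ and every other zero contributes a positive amount, we also get $\V=\{01\}$.

For (E3), note that neither branch expands distances and that $\phi_1^n(\U)$ has length at most $Cq^n$. So, in passing from $v$ to $vo^nv'$, each point at which a zero of $v$ is applied moves by at most $Cq^n$. Since $V$ is Lipschitz, this proves (E3) for $E$. For $E^*$, recall that the intervals $\phi_0^i(\phi_1(\U))$, $i\ge0$, have disjoint interiors. By the usual distortion estimate, $\sum_i\sup_{\phi_1(\U)}(\phi_0^i)'$ is therefore finite. Hence the movements within one block add up to at most $Cq^n$, and (E3) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{farey}]
A conjugacy as in (3) is bi-Lipschitz, it preserves Lyapunov exponents, and it also conjugates the jump transformations. So (3) implies (1) and (2).

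Suppose now that (1) or (2) holds. By \eqref{legendre}, the corresponding pressure functions agree. Since free energies tend to zero, Lemma \ref{fareysystems} shows that $\chi=\tilde\chi$, that is, $\rho=\tilde\rho$, and that the corresponding free energies agree for large $t$. We can thus apply Corollary \ref{match}. From $\Delta=\tilde\Delta$ we get $W(x^*)=\tilde W(\tilde x^*)$. Put
\[
w_n:=W\bigl(\phi_1^n(\phi_0(x^*))\bigr)-W(x^*),\qquad\text{so that}\qquad w_n\sim\omega\rho^n .
\]
The interactions are $J(n)=-w_n$ in the first system and $J(n)=w_{n+1}$ in the second. In either case, the sequences $(w_n)$ and $(\tilde w_n)$ take the same values near zero. Their moduli are eventually strictly decreasing, and so there is an integer $k$ with $\tilde w_n=w_{n+k}$ for all large $n$. Then $\tilde\omega=\omega\rho^k$, and (d) forces $k=0$.

Put $Z:=K/K(\phi_0(x^*))$ and $\Psi:=Z\circ\phi_0\circ Z^{-1}$. In the coordinate $Z$, the branch $\phi_1$ is multiplication by $\rho$. We have $\Psi(0)=1$ and
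\[
-\log\Psi'(\rho^n)=W(x^*)+w_n .
\]
Hence the analytic functions $\Psi'$ and $\tilde\Psi'$ agree on a sequence tending to zero. It follows that $\Psi=\tilde\Psi$ on $Z(\U)\cap\tilde Z(\U)$.

Finally, we have $Z(\U)=[\rho\ell,\ell]$, where $\ell:=Z(0)>0$ is the only fixed point of $\Psi$. The same holds for $\tilde Z$. The smaller of $\ell$ and $\tilde\ell$ is fixed by both $\Psi$ and $\tilde\Psi$, and so $\ell=\tilde\ell$. Therefore $\tilde Z^{-1}\circ Z$ is a real-analytic diffeomorphism of $\U$ which conjugates $\phi_i$ to $\tilde\phi_i$ for $i=0,1$.
\end{proof}

\subsection{Circle maps}
Let $f$ be locked, with the notation of Section \ref{sec:coord}. Choose a periodic orbit $\OO'\ne\OO$. Let $I$ be the component of $\T\setminus f^{-k}(\OO')$ which contains $x_0$, where $k$ is so large that the closure of $I$ contains no other point of $\OO$. We identify $I$ with its lift containing $x_0$.

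The set $f^{-k}(\OO')$ is forward invariant. So an inverse branch of an iterate of $f$, defined on $I$, has its image either inside $I$ or disjoint from $I$. The branches with image inside $I$ form a monoid, which is freely generated by the inverse branches of the first return map to $I$. We take the latter as our letters, and we write $\phi_v$ for the branch given by a word $v$. The length of a letter is its return time, and $o$ is the branch of $f^p$ which fixes $x_0$. For $b\ne o$ we put $\|b\|:=|b|$.

Each $\phi_v$ is the restriction of the inverse of a lift of $f^{|v|}$, and we use this to extend it to $\R$. We define
\[
\Psi_v:=K\circ\phi_v\circ K^{-1},\qquad B_v:=\e^{|v|\chi}\,\Psi_v,\qquad E(v):=-\log B_v'(0).
\]
Thus $B_v$ is an increasing real-analytic diffeomorphism of $\R$. Since $\Psi_o(y)=y/\lambda$, the chain rule gives
\begin{equation}\label{pair}
E(vo^nv')=-\log B_v'\bigl(\lambda^{-n}\Psi_{v'}(0)\bigr)+E(v').
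\end{equation}
Note that $\Psi_v(0)\ne0$ unless $v$ is a power of $o$.

\begin{lem}\label{circlesystem}
This is an excursion system, with free energy $Q(t)=P_f(t)+t\chi$.
\end{lem}
\begin{proof}
Condition (E1) is clear. By bounded distortion, the functions $\log B_v'$ are uniformly Lipschitz on $K(I)$. They are constant if $\|v\|=0$. So (E3) follows from \eqref{pair}.

For (E2), there are at most $d^k$ letters of length $k$. Let $y_n$ be the fixed point of $\phi_{vo^n}$. The excess of its periodic orbit equals $-\log B_v'(\lambda^{-n}K(y_n))$, which tends to $E(v)$ as $n\to\infty$. Consider the part of this orbit which corresponds to a letter $b\ne o$ of $v$. Its initial point lies in the closure of $I\setminus\phi_o(I)$, and hence at a definite distance from $\OO$. A point sufficiently close to $\OO$ enters $I$ in fewer than $p$ steps. So the points with indices $1,\dots,|b|-p$ are also at a definite distance from $\OO$. Altogether, this accounts for at least $|b|/p$ points. Now \eqref{locked} gives $E(v)\ge c\|v\|$.

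Finally, the words of length $n$ correspond to the points $y=\phi_v(x_0)$ of $f^{-n}(x_0)\cap I$, and $\e^{-E(v)}$ is comparable to $\e^{n\chi}/(f^n)'(y)$. Since an iterate of $f$ maps $I$ onto $\T$, restricting the sum in the definition of $P_f$ to $I$ does not change its growth rate.
\end{proof}

The following lemma replaces property (d) of the previous subsection.

\begin{lem}\label{commutator}
Let $v$ be a reduced word, and let $\mu=\lambda^N$ with $N\in\N$. Put $K_v:=\e^{|v|\chi}K$. Then there is a rational number $s\ne0$ such that
\[
\mu^{-1}B_v(\mu x)=K_v\circ T_s\circ K_v^{-1}(B_v(x))\qquad\text{for all }x\in\R .
\]
Consequently, $D(x):=\mu^{-1}B_v(\mu x)-B_v(x)$ equals $R(B_v(x))$, for a function $R$ as in Lemma \ref{displacement}. In particular, $D$ is bounded and has no limit at $+\infty$ or at $-\infty$, and $B_v$ is not affine.
\end{lem}
\begin{proof}
In the coordinate $\theta$, the map $\phi_v$ takes the form $\xi\mapsto d^{-|v|}\xi+a$, with $a\ne0$ rational, and $\F^N$ is multiplication by $M:=d^{pN}$. Hence
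\[
\F^{-N}\circ\phi_v\circ\F^N=T_s\circ\phi_v,\qquad\text{where } s:=a(1/M-1).
\]
Composing with $K_v$ on the left and with $K^{-1}$ on the right gives the identity. If $B_v$ were affine, then $D$ would be constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{circle} (2)]
If $\pi\circ f=k\circ\pi$ for a real-analytic local diffeomorphism $\pi$, then the level sets of the Lyapunov exponent of $f$ are the preimages under $\pi$ of those of $k$. So maps with a common quotient have the same spectrum.

For the converse, let $f$ and $g$ be locked and have the same spectrum. Objects belonging to $g$ carry a tilde. By \eqref{legendre} we have $P_f=P_g$, and this is all that we shall use. Since $P_f(0)=\log d$, the degrees agree. By Lemma \ref{circlesystem} and Proposition \ref{second}, we have $\chi=\tilde\chi$ and $Q=\tilde Q$. So Corollary \ref{match} applies.

\emph{Step 1: a functional identity.} Fix $v\in\V$, and put $B:=B_v$ and $a:=\Psi_v(0)\ne0$. The analytic function $G:=-\log B'-\Delta$ vanishes at zero. By Lemma \ref{commutator} it is not constant, and so it vanishes there to some finite order $j$. By \eqref{pair}, we have $J_{v,v}(n)=G(a\lambda^{-n})$. These numbers are eventually non-zero and distinct, and they tend to zero.

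By Corollary \ref{match}, almost all of them are interactions of $g$. Since $\tilde\V$ is finite, there are $\tilde v,\tilde v'\in\tilde\V$ and a sequence of pairs $(n,m)$, with $n,m\to\infty$, such that
\[
G(a\lambda^{-n})=\tilde G\bigl(\tilde\Psi_{\tilde v'}(0)\,\tilde\lambda^{-m}\bigr).
\]
Here $\tilde G:=-\log\tilde B'-\Delta$ and $\tilde B:=\tilde B_{\tilde v}$. Let $\tilde\jmath$ be the order of vanishing of $\tilde G$ at zero. Recall that $\lambda=\e^{p\chi}$ and $\tilde\lambda=\e^{\tilde p\chi}$. Comparing leading terms, we see that the integers $\tilde\jmath\tilde pm-jpn$ converge, and so they are eventually constant. With $\kappa:=j/\tilde\jmath$, it follows that $\tilde\lambda^{-m}$ is eventually a fixed multiple of $(\lambda^{-n})^\kappa$. Thus there is $\tilde a\ne0$ such that
\begin{equation}\label{power}
B'(ax)=\tilde B'(\tilde ax^\kappa)
\end{equation}
holds on a sequence of points $x\searrow0$. Both sides are analytic in $x^{1/\tilde\jmath}$ near zero, and analytic in $x$ on $(0,\infty)$. Hence \eqref{power} holds for all $x>0$.

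\emph{Step 2: the exponent $\kappa$ equals $1$.} The number $\mu:=\e^{p\tilde p\tilde\jmath\chi}$ is a power of $\lambda$, and $\tilde\mu:=\mu^\kappa=\e^{p\tilde pj\chi}$ is a power of $\tilde\lambda$. Let $D$ and $\tilde D$ be the functions which Lemma \ref{commutator} associates with $(v,\mu)$ and $(\tilde v,\tilde\mu)$. Since $D'(x)=B'(\mu x)-B'(x)$, the identity \eqref{power} gives $D'(ax)=\tilde D'(\tilde ax^\kappa)$ for $x>0$. Therefore,
\[
D(aY)-D(a)=\frac a\kappa\int_1^{Y^\kappa}\tilde D'(\tilde ay)\,y^{1/\kappa-1}\,dy .
\]
If $\kappa>1$, then the integral converges as $Y\to\infty$ by Dirichlet's test, because $\tilde D$ is bounded. This contradicts Lemma \ref{commutator}. The case $\kappa<1$ is excluded in the same way, with the roles of $f$ and $g$ exchanged. So $\kappa=1$ and $\tilde\mu=\mu$.

\emph{Step 3: the maps $B$ and $\tilde B$ coincide.} We replace $\tilde K$ by $(a/\tilde a)\tilde K$ in the definition of $\tilde B$. This does not affect Lemmas \ref{displacement} and \ref{commutator}. Now \eqref{power} says that $B'=\tilde B'$ on a half-line, and hence on $\R$. So $\tilde B=B+b$ for a constant $b$, and $\tilde D=D+b(\mu^{-1}-1)$. In terms of the functions $R$ and $\tilde R$ of Lemma \ref{commutator}, this reads
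\[
\tilde R(y+b)=R(y)+b(\mu^{-1}-1)\qquad\text{for all }y\in\R .
\]
Both functions satisfy \eqref{mean}, and therefore $b=0$.

\emph{Step 4: the common quotient.} Consider the real-analytic diffeomorphism $H:=\tilde K_{\tilde v}^{-1}\circ K_v$ of $\R$. Since $B=\tilde B$, Lemma \ref{commutator} shows that $H\circ T_s=\tilde T_{\tilde s}\circ H$ for some non-zero rationals $s$ and $\tilde s$. Moreover, $H$ conjugates $\F^{\tilde pj}$ to $\tilde\F^{pj}$, since each of these becomes multiplication by $\mu$ in its Koenigs coordinate. With $M:=d^{p\tilde pj}$, the homeomorphism $\bar H:=\tilde\theta\circ H\circ\theta^{-1}$ therefore satisfies
\[
\bar H(\xi+s)=\bar H(\xi)+\tilde s\qquad\text{and}\qquad\bar H(M\xi)=M\bar H(\xi).
\]
This gives $\bar H(\xi)=\xi\tilde s/s$ on the dense set $s\Z[1/M]$, and hence on $\R$.

Let $\hat f$ and $\hat g$ be lifts of $f$ and $g$. In the coordinate $\theta$, both $\hat f$ and $H^{-1}\circ\hat g\circ H$ are now affine, with slope $d$ and rational constant term. Hence $H^{-1}\circ\hat g\circ H=T_\beta\circ\hat f$ for a rational $\beta$. Also, $H^{-1}(H(x)+1)=T_{s/\tilde s}(x)$. This shows that $T_1$, $T_\beta$ and $T_{s/\tilde s}$ are all real-analytic diffeomorphisms.

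The numbers $1$, $\beta$ and $s/\tilde s$ generate a group of the form $N^{-1}\Z$ with $N\in\N$. So $T:=T_{1/N}$ is an increasing real-analytic diffeomorphism, and $T^N(x)=x+1$. Then $\Pi:=\sum_{i=0}^{N-1}T^i$ is a real-analytic diffeomorphism of $\R$ with $\Pi\circ T=\Pi+1$. Since $\hat f\circ T=T^d\circ\hat f$, the map $\Pi\circ\hat f\circ\Pi^{-1}$ is the lift of a real-analytic circle map $k$. Since $T_1$ and $T_{s/\tilde s}$ are powers of $T$, the maps $\Pi$ and $\Pi\circ H^{-1}$ descend to local diffeomorphisms $\pi_1$ and $\pi_2$ of $\T$. By construction, $\pi_1\circ f=k\circ\pi_1$. Since $T_\beta$ is a power of $T$ as well, we also have $\pi_2\circ g=k\circ\pi_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unmarked}]
Let $f$ be locked at $\OO$. The hypothesis gives $P_f=P_g$. By induction on $n$, it also shows that $f$ and $g$ have the same multiset of multipliers at points of least period $n$. Every periodic orbit of $f$ other than $\OO$ leaves a fixed neighbourhood of $\OO$, and so by \eqref{locked} its excess is at least some $c_1>0$. Hence $g$ has exactly one periodic orbit of exponent $\chi$, and all its other periodic orbits have excess at least $c_1$. By Lemma \ref{gap}, the map $g$ is locked. The previous proof now applies.
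\end{proof}

\section{Some examples}\label{examples}

We begin with the Farey map $F$ and the Gauss map $L_F$. By \eqref{VFarey}, we have $V(x^*)=\log(5/4)$ and $W(x^*)=\log(4\gamma^2/5)$. So the first order law in Proposition \ref{second} reads
\[
P_F(-t)-2t\log\gamma\sim\Bigl(\frac45\Bigr)^t\qquad\text{and}\qquad P_{L_F}(t)+2t\log\gamma\sim\Bigl(\frac5{4\gamma^2}\Bigr)^t .
\]
In both cases, the cheapest excursion is a single partial quotient $2$ in a continued fraction whose other entries all equal $1$. The interactions are given by
\[
w_n=2\log\Bigl(1+\tfrac14(-\gamma^{-2})^{n+1}\Bigr).
\]
It was observed in \cite{KMS} that the spectral sets of these two maps meet only at the point $2\log\gamma$. Our proof recovers the system from the behaviour of either spectrum at this point.

Next, consider the $\alpha$-Farey maps of \cite{KMS} whose partitions have the lengths $a_n=2\cdot3^{-n}$ and $a_n=2^{n-1}3^{-n}$, respectively. These are the tent maps with slopes $(3,-3/2)$ and $(3/2,-3)$, and so they are Farey systems in our sense. Both have the pressure function $\log((1/3)^u+(2/3)^u)$, and hence they have the same Lyapunov spectrum. Their multipliers at the origin differ, so they are not smoothly conjugate. This shows that Theorem \ref{farey} does not extend to all Farey systems.

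Finally, consider the circle maps
\[
f(x):=3x-\frac1{2\pi}\sin2\pi x\qquad\text{and}\qquad g(x):=3x+\frac12-\frac1{4\pi}\sin4\pi x .
\]
The derivative of $f$ is smallest exactly at the fixed point $0$. The derivative of $g$ is smallest exactly on the orbit $\{0,1/2\}$, which has period two. So both maps are locked. Since $2g(x)=f(2x)$ modulo $1$, they have the common quotient $f$, and hence the same Lyapunov spectrum. However, the fixed points of $f$ have multipliers $2$ and $4$, whereas both fixed points of $g$ have multiplier $4$. Thus $f$ and $g$ are not smoothly conjugate, and the covers in Theorem \ref{circle} cannot be avoided.

\end{document}
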